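\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{introcorollary}{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Boundedness of base loci on abelian varieties]{Base loci on abelian varieties have bounded singularities in each codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
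The base scheme of a complete linear system on a complex abelian variety has multiplicity at most $c!/2$ along every component of codimension $c\ge 2$, whatever the dimension and the line bundle. Multiplicity $(c-1)!$ occurs for every $c$. The case $c=2$ is Debarre's conjecture, of which we obtain a short new proof. We also show that the log canonical thresholds of base ideals at points of a given codimension take only finitely many values.
\end{abstract}

\maketitle

Let $L$ be an effective line bundle on a complex abelian variety $A$, and let $\fb_L$ be the base ideal of $|L|$. By the classical decomposition theorem \cite[Theorem 4.3.1]{bl}, the base scheme is reduced in codimension one. Debarre \cite[Conjecture 2]{d} conjectured that it is generically reduced along its components of codimension two. This is the statement needed in the algebro-geometric approach to Novikov's conjecture of \cite{acp}. Motivated by it, and by the question whether $\fb_L$ is always radical, Pareschi \cite{p} proved that $\lct(\fb_L)\ge 1$, with equality only in the presence of a fixed divisor.

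Debarre's conjecture was recently proved by Meng and Popa \cite{mp} and by Huang and Jiang \cite{hj}. They deduce it from Beauville's conjectural characterization of hyperelliptic Jacobians, which they establish using Hodge modules and a classification theorem of Chen \cite{c}. Huang and Jiang also found a base scheme on an abelian threefold consisting of double points. This leaves open how non-reduced a base scheme can be in codimension three or more. B\'ezout's theorem gives a bound, but one which grows with $\dim A$. Our main result is that only the codimension matters, and it determines the worst case up to a linear factor.

\begin{thmA}
Let $c\ge 2$.

\noindent{\rm (a)} For every effective line bundle $L$ on a complex abelian variety $A$, and every irreducible component $Z$ of codimension $c$ of its base locus,
\[
\operatorname{length}(\OO_{A,Z}/\fb_L)\ \le\ e_Z(\fb_L)\ \le\ \frac{c!}{2},
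\]
where $e_Z$ is the Hilbert--Samuel multiplicity.

\noindent{\rm (b)} In every dimension $g\ge c$ there are examples, with $L$ ample, in which the length and the multiplicity are both equal to $(c-1)!$.
\end{thmA}

The bound on $e_Z$ holds for all distinguished subvarieties of $\fb_L$ of codimension $c$, including the embedded ones (see \S\ref{s:dist}). We expect the exact maximum to be $(c-1)!$, but we do not prove this for $c\ge 3$.

Pareschi also asked for a better understanding of the log canonical thresholds of base ideals. They turn out to be bounded in the same sense. We write $\lct_Z$ for the threshold at the generic point of $Z$.

\begin{thmB}
For every $c$ there is a finite set $\Sigma_c\subset\Q$ such that $\lct_Z(\fb_L)\in\Sigma_c$ for every effective line bundle $L$ on a complex abelian variety and every subvariety $Z$ of codimension $\le c$ contained in the base locus.
\end{thmB}

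The method gives a uniform substitute for the radicality of $\fb_L$, and it applies to theta divisors as well.

\begin{introcorollary}
{\rm (a)} At the generic point of any subvariety of codimension $c\ge 2$ one has $(\sqrt{\fb_L})^{\,c\cdot c!/2}\subset\fb_L$.

\noindent{\rm (b)} Let $(A,\Theta)$ be principally polarized and let $S\subset A$ be a non-empty subset. The scheme $\bigcap_{x\in S}(\Theta+x)$ has multiplicity at most $c!$ along each component of codimension $c$, and this is sharp for every $c$. If $S$ is a finite subgroup and $c\ge2$, the multiplicity is at most $c!/2$.

\noindent{\rm (c)} The singular scheme of $\Theta$ has multiplicity at most $c!$ along each component $Z$ of codimension $c$ in $A$. In particular $\operatorname{mult}_Z\Theta\le 1+\sqrt[c]{c!}$.
\end{introcorollary}

For isolated singularities, bounds of the same order as (c) are in \cite{cgs} and \cite[\S 29]{mup}.

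The proof of Theorem A uses no vanishing theorem. The class of a subvariety of codimension $c$ defines a semipositive operator on holomorphic $c$-forms. For divisors this is the classical endomorphism of Morikawa and Matsusaka \cite[\S5.4]{bl}, and in general it is a form of the pairing behind Ran's notion of nondegeneracy \cite{r}. B\'ezout's theorem, in the version of Fulton \cite{f} and Ein--Lazarsfeld \cite{el}, bounds each eigenvalue of this operator by $c!/e_Z$. On the other hand the eigenvalues are algebraic integers, and their conjugates obey the same bound because they come from conjugate abelian varieties. This gives $e_Z\le c!$. A reduction modulo a prime shows that some non-zero eigenvalue is not a unit, which gives the factor $2$. Theorem B combines this kind of bound with the generic limits of de Fernex and Musta\c t\u a \cite{dfm}.

\section{Background material on cycles and singularities}

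\subsection{Notation}\label{s:not}
We work over $\C$, and subvarieties are irreducible. Let $L$ be an ample line bundle on $A=V/\Lambda$, and let $E$ be $c_1(L)$, viewed as an alternating form. Put
\[
\Lambda^\perp=\{v\in V\mid E(v,\Lambda)\subset\Z\},\qquad K(L)=\Lambda^\perp/\Lambda .
\]
Thus $K(L)$ is the group of translations preserving $L$, and $\fb_L$ is $K(L)$-invariant. Let
\[
\varphi\colon A\longrightarrow X:=A/K(L)=V/\Lambda^\perp
\]
be the quotient, and let $\lambda\in NS(X)_\Q$ be the ample class with $\varphi^*\lambda=c_1(L)$. The map $v\mapsto E(v,\cdot)$ identifies $\Lambda$ with $H^1(X,\Z)$, so that $H^k(X,\Z)=\bigwedge^k\Lambda$. Since $E$ has type $(1,1)$, the subspace
\[
\Omega:=H^0(X,\Omega^1_X)\subset\Lambda_\C
\]
is isotropic for $E$.

For a subvariety $Z\subset A$, let $B_Z$ be the neutral component of its stabilizer. Let $A_Z$ be the complementary abelian subvariety, whose lattice is
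\[
\Lambda_Z=\{v\in\Lambda\mid E(v,\Lie B_Z)=0\}=H^1(X/\varphi(B_Z),\Z).
\]
We set $d(Z)=h^0(L|_{A_Z})$, so that $d(Z)^2=\det(E|_{\Lambda_Z})$.

\subsection{Distinguished subvarieties}\label{s:dist}
Let $\fa\ne0$ be an ideal sheaf on a smooth variety. Let $\nu$ be its normalized blow-up, with exceptional Cartier divisor $F=\sum r_iF_i$. The images $\nu(F_i)$ are the \emph{distinguished subvarieties} of $\fa$. For a subvariety $Z$ of codimension $c\ge 1$ define $e_Z(\fa)$ by
\[
e_Z(\fa)\,[Z]=\sum_{\nu(F_i)=Z}r_i\,\nu_*\big((-F)^{c-1}\cdot F_i\big).
\]
As $-F$ is $\nu$-ample, $r_i\le e_Z(\fa)$ whenever $\nu(F_i)=Z$. If $Z$ is a component of the zero locus of $\fa$, then $e_Z(\fa)$ is the Hilbert--Samuel multiplicity \cite[\S4.3]{f}. This is at least the colength of $\fa$ at $Z$, because the ambient local ring is Cohen--Macaulay. These notions are compatible with smooth pullback.

If $\fa\otimes L^n$ is a quotient of a nef vector bundle, then $n\nu^*L-F$ is a quotient of the pullback of that bundle, and hence is nef.

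\subsection{The operator attached to a cycle}\label{s:op}
For $v\in\Lambda_\C$ let $\iota_v$ be contraction with $v$ on $H^*(X,\C)=\bigwedge\Lambda_\C$. Then $\iota_vw=E(w,v)$ for $w\in\Lambda_\C$, and $\iota_v\lambda=v$. A class $\gamma\in H^{2c}(X,\C)$ defines the endomorphism
\begin{equation}\label{eq:T}
v_1\wedge\dots\wedge v_c\longmapsto\iota_{v_1}\cdots\iota_{v_c}\gamma
\end{equation}
of $\bigwedge^c\Lambda_\C$. If $\gamma$ has type $(c,c)$, this endomorphism preserves $\bigwedge^c\Omega$, because $\Omega$ is isotropic. We denote by $T_\gamma$ its restriction to $\bigwedge^c\Omega$. When $\gamma$ is the class of a subvariety $W\subset X$ we write $T_W$. We need four properties.

\smallskip\noindent (a) \emph{$T_{\lambda^c}=c!\cdot\mathrm{id}$.}

Write $\lambda=\sum\omega_k$ with $\omega_k=\frac{\sqrt{-1}}{2}\,\xi_k\wedge\bar\xi_k$, where $\xi_1,\dots,\xi_g$ is an orthonormal basis of $\Omega$. From $\iota_{\xi_j}\xi_k=0$ and $\iota_{\xi_j}\lambda=\xi_j$ we get $\iota_{\xi_j}\omega_k=\delta_{jk}\xi_k$. Hence the operator of $\omega_{k_1}\cdots\omega_{k_c}$ is the orthogonal projection onto the line spanned by $\xi_{k_1}\wedge\dots\wedge\xi_{k_c}$. Summing over all sets of $c$ indices gives (a).

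\smallskip\noindent (b) \emph{$T_W$ is Hermitian and semipositive. Its image is spanned by the lines $\det N^*_w$, where $N^*_w\subset\Omega$ is the conormal space at a smooth point $w\in W$. In particular $T_W\neq0$.}

Let $\eta_w=\omega_1\cdots\omega_c$ be the invariant form built as above from an orthonormal basis of $N^*_w$. Pairing with invariant forms shows that
\[
[W]=\operatorname{vol}(X)^{-1}\int_W\eta_w\,d\!\operatorname{vol}(w).
\]
So $T_W$ is an integral, against a positive measure, of the orthogonal projections onto the lines $\det N_w^*$.

\smallskip\noindent (c) \emph{The eigenvalues of $T_W$ are algebraic integers.}

Indeed, for $\gamma=[W]$ the map \eqref{eq:T} preserves the lattice $\bigwedge^c\Lambda$.

\smallskip\noindent (d) \emph{Let $t$ be an eigenvalue of $T_W$ and let $\sigma\in\Aut(\C)$. Then $\sigma(t)$ is an eigenvalue of the operator $T_{W^\sigma}$, formed with respect to $(A^\sigma,L^\sigma)$.}

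By (a) and its proof, $t$ is an eigenvalue exactly when $[W]-t\lambda^c/c!$ is a degenerate tensor in
\[
H^c(X,\Omega_X^c)=H^0(X,\Omega^c_X)\otimes H^c(X,\OO_X).
\]
The topological class of a cycle agrees with its algebraically defined class in this space, up to a non-zero factor depending only on $c$ (see \cite[\S1]{de}). So the condition on $t$ is algebraic, and it is preserved by base change along $\sigma$.

\subsection{Conormal vectors}\label{s:gauss}
We use the following fact (see Weissauer \cite{w}):

\smallskip\noindent\emph{If a subvariety $W$ of an abelian variety $Y$ has finite stabilizer, then a general holomorphic $1$-form on $Y$ is conormal to $W$ at some smooth point.}

\smallskip Here is the argument. The conormal variety $\Gamma\subset Y\times H^0(\Omega^1_Y)$ is irreducible and Lagrangian. Suppose that the closure $\Gamma'$ of its second projection is a proper subvariety. By the Lagrangian condition, the fibre over a general $\xi\in\Gamma'$ has constant tangent space at its general points, namely the annihilator of $T_\xi\Gamma'$. Its components are therefore translates of non-zero abelian subvarieties. There are only countably many abelian subvarieties, so one of them stabilizes $\Gamma$, and hence $W$. This is a contradiction.

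\subsection{Thresholds of power series}\label{s:lct}
We refer to \cite{dfm} and \cite[Chapter 9]{laz} for the following facts. Let $K$ be a field of characteristic zero, and let $\fm$ be the maximal ideal of $K[[x]]=K[[x_1,\dots,x_c]]$. The log canonical threshold of an ideal $\fa\subset K[[x]]$ is computed on a log resolution, with the conventions $\lct(0)=0$ and $\lct(1)=\infty$. It is monotone in $\fa$ and depends only on the integral closure of $\fa$. Thresholds are unchanged by completion, by field extension and by adjoining variables. For $\fa\subset\fm$ one has
\begin{equation}\label{eq:trunc}
\lct(\fa)\le\lct(\fa+\fm^l)\le\lct(\fa)+c/l .
\end{equation}
The function $f\mapsto\lct((f)+\fm^l)$ on the affine space $(\C[x]/\fm^l)^r$ is constructible and lower semicontinuous, and its level sets are compatible with field extensions.

Finally, the thresholds of ideals on smooth varieties of a fixed dimension satisfy the ascending chain condition \cite[Theorem 1.1]{dfem}.

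\section{Proofs}

\subsection{An arithmetic lemma}
We keep the notation of \S\ref{s:not}.

\begin{lemma}\label{lem}
Let $Z\subset A$ be a subvariety of codimension $c\ge1$, and let $W=\varphi(Z)$. There is $\sigma\in\Aut(\C)$ such that $T_{W^\sigma}$ has an eigenvalue $\ge1$. If $d(Z)>1$, there is $\sigma$ such that $T_{W^\sigma}$ has an eigenvalue $\ge2$.
\end{lemma}

\begin{proof}
By \S\ref{s:op}, $T_W$ has non-zero eigenvalues, and each of them is a totally positive algebraic integer. Such a number $t$ has norm at least $1$, so it has a conjugate $\ge1$. If all its conjugates are $<2$, then the norm of $t-1$ is an integer of absolute value $<1$, so $t=1$. By \S\ref{s:op}(d) it remains to show that, when $d(Z)>1$, the non-zero eigenvalues of $T_W$ are not all equal to $1$. Suppose that they are. Then $T_W$ is the identity on its image $S$.

The subvariety $W$ is the preimage of a subvariety of $X/\varphi(B_Z)$ with finite stabilizer. Let $n$ be the dimension of this quotient and let $\Omega_Z\subset\Lambda_Z\otimes\C$ be its space of holomorphic $1$-forms. Then $[W]\in\bigwedge^{2c}\Lambda_Z$ and $S\subset\bigwedge^c\Omega_Z$. We claim that
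\begin{equation}\label{eq:cover}
\text{for every $\xi\in\Omega_Z$ there is $0\ne\omega\in S$ with $\xi\wedge\omega=0$.}
\end{equation}
For general $\xi$, by \S\ref{s:gauss} and \S\ref{s:op}(b), we can take for $\omega$ the determinant of a conormal space containing $\xi$. The condition on $\xi$ is closed because $\mathbb P(S)$ is compact. This proves \eqref{eq:cover}.

Let $p$ be a prime dividing $d(Z)$. Choose a valuation ring $R$ with fraction field $\C$ whose maximal ideal $\fn$ contains $p$, and put $M=\Lambda_Z\otimes R$. A finitely generated torsion-free $R$-module is free, so $\Omega_Z\cap M$ is a direct summand of $M$ of rank $n$. Its reduction is an $n$-dimensional isotropic subspace of the $2n$-dimensional space $M/\fn M$, on which $E$ is degenerate. This subspace meets the radical of $E$ non-trivially. Otherwise it would embed as an isotropic subspace of a symplectic space of dimension less than $2n$.

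So there is a vector $\xi\in\Omega_Z\cap M$ with
\[
\xi\notin\fn M,\qquad E(\xi,M)\subset\fn .
\]
Since $[W]\in\bigwedge^{2c}\Lambda_Z$, it follows that $\iota_\xi[W]\in\fn\bigwedge^{2c-1}M$.

Take $\omega$ as in \eqref{eq:cover}, and scale it so that it lies in $\bigwedge^cM$ but not in $\fn\bigwedge^cM$. The vector $\xi$ is part of a basis of $M$, so $\omega=\omega'\wedge\xi$ with $\omega'\in\bigwedge^{c-1}M$. Now \eqref{eq:T} gives $T_W\omega\in\fn\bigwedge^cM$. This contradicts $T_W\omega=\omega$.
\end{proof}

\subsection{Invariant ideals}
All our results follow from the next statement. For a principal polarization its invariance hypothesis is empty.

\begin{theorem}\label{th:inv}
Let $L$ be an ample line bundle on $A$, and let $\fa\ne0$ be a $K(L)$-invariant ideal sheaf such that $\fa\otimes L^n$ is a quotient of a nef vector bundle, where $n\ge1$. Then for every subvariety $Z$ of codimension $c\ge1$
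\[
e_Z(\fa)\le c!\,n^c .
\]
If $d(Z)>1$, then $e_Z(\fa)\le c!\,n^c/2$.
\end{theorem}

\begin{proof}
The ideal $\fa$ is the inverse image of an ideal $\fa'$ on $X$. As $\varphi$ is \'etale, $e:=e_Z(\fa)$ equals $e_W(\fa')$, where $W=\varphi(Z)$. Let $\nu$ be the normalized blow-up of $\fa'$, with exceptional divisor $F=\sum r_iF_i$. The class $D=n\nu^*\lambda-F$ is nef, because by \S\ref{s:dist} its pullback under a finite cover is nef.

Factoring $(n\nu^*\lambda)^c-D^c$ and pushing forward, we get
\[
n^c\lambda^c=\nu_*(D^c)+\sum_{j=0}^{c-1}\sum_i r_i\,(n\lambda)^{c-1-j}\cdot\nu_*(D^j\cdot F_i).
\]
Every term on the right is a limit of classes of effective $\Q$-cycles. If $\nu(F_i)=W$, then $\nu_*(D^{c-1}\cdot F_i)=\nu_*((-F)^{c-1}\cdot F_i)$ for dimension reasons. So the terms with $j=c-1$ and $\nu(F_i)=W$ add up to $e\,[W]$. By \S\ref{s:op}(a) and (b), the operator
\[
c!\,n^c\cdot\mathrm{id}-e\,T_W
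\]
is semipositive.

The hypotheses and the number $e$ are unchanged when all the data are conjugated by $\sigma\in\Aut(\C)$. Hence $e\,t\le c!\,n^c$ for every eigenvalue $t$ of every $T_{W^\sigma}$. We conclude by Lemma \ref{lem}.
\end{proof}

\subsection{Proof of Theorem A}\label{s:A}
(a) We prove the bound on $e_Z(\fb_L)$ for every distinguished subvariety $Z$ of codimension $c\ge2$. An effective line bundle is the pullback of an ample one on a quotient of $A$ by an abelian subvariety, and so is its base ideal. We may therefore assume that $L$ is ample.

Theorem \ref{th:inv} applies to $\fb_L$ with $n=1$, so it suffices to check that $d(Z)>1$. Suppose that $d(Z)=1$. Then $E$ is unimodular on $\Lambda_Z$, which is therefore an orthogonal direct summand of $\Lambda$. Hence
\[
A=A_Z\times B_Z,\qquad L=\OO(\Theta_1)\boxtimes L_2,\qquad \fb_L=\OO(-\Theta_1)\boxtimes\fb_{L_2},
\]
where $\Theta_1$ is a theta divisor on $A_Z$. Since $Z$ dominates $B_Z$, the ideal $\fb_L$ is principal at the generic point of $Z$. This is impossible for a distinguished subvariety of codimension $c\ge2$.

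\smallskip\noindent (b) The examples come from the translates of a hyperelliptic theta divisor that appear in the periodic Toda lattice (see \cite{avm}). Put $n=c-1$, and let $C$ be the smooth projective curve of genus $n$ with affine equation $y^2=x^{2c}-1$. Let $p,p'$ be its two points at infinity, which are exchanged by the hyperelliptic involution. The function $y-x^c$ has divisor $\pm c(p-p')$, so the point $a=[p-p']$ of the Jacobian $J$ satisfies $ca=0$.

Identify $J$ with $\operatorname{Pic}^{n-1}(C)$, and consider the translates
\[
\Theta_j=\{M\mid h^0(M+j(p-p'))>0\}
\]
of the theta divisor. We claim that, as sets,
\begin{equation}\label{eq:toda}
\Theta_0\cap\dots\cap\Theta_{k-1}=(k-1)p'+W_{n-k}\qquad(1\le k\le n),
\end{equation}
where $W_d$ is the set of effective classes of degree $d$.

The inclusion $\supset$ and the case $k=1$ are clear. Assume \eqref{eq:toda} for some $k<n$, and let $M=(k-1)p'+D$, with $D$ effective, lie in $\Theta_k$. We must show that $D-p'$ is equivalent to an effective divisor, so we may assume that $p'\notin D$. Some member of $|kp+D|$ contains $p'$, hence $h^0(kp+D)\ge2$. A moving divisor of degree $n$ is special, so on a hyperelliptic curve it contains a member $q+q'$ of the $g^1_2$. Since $p'$ does not occur in $kp+D$, neither $q$ nor $q'$ is $p$. Thus $D\ge q+q'\sim p+p'$, which proves \eqref{eq:toda}.

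So $\Theta_0,\dots,\Theta_{n-1}$ meet only at $M_0=(n-1)p'$. Their intersection there has length $(\Theta_0^n)=n!$. Moreover $M_0\notin\Theta_n$, because $h^0(np)=1$.

Now take an elliptic curve $C'$ with a point $b$ of order $c$. Give $J\times C'$ the product principal polarization, and let $H$ be the subgroup generated by $(a,b)$. The translates of the theta divisor by $H$ are
\[
(\Theta_j\times C')+(J\times\{-jb\}),\qquad 0\le j\le n.
\]
At the point $(M_0,-nb)$ their local equations generate the ideal
\[
(\theta_0,\dots,\theta_{n-1},u),
\]
where $\theta_j$ is a local equation of $\Theta_j$ and $u$ is a local parameter on $C'$. This is a complete intersection of codimension $c$ and length $n!=(c-1)!$.

By \cite[\S2.3]{p}, the intersection of the translates of a theta divisor by a finite subgroup pulls back, under a suitable isogeny, to the base scheme of the pulled back line bundle. Isogenies are \'etale, so this settles the case $g=c$. For $g>c$, take the product with an abelian variety carrying a globally generated ample line bundle. \qed

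\subsection{Proof of Theorem B}
As above, we may restrict to ample line bundles. We argue by induction on $c$, starting from $\Sigma_0=\emptyset$.

The threshold at the generic point of a subvariety of codimension $c$ can be computed on a general smooth $c$-dimensional section. These numbers therefore satisfy the ascending chain condition. So it is enough to rule out a strictly decreasing sequence
\[
\tau_i=\lct_{Z_i}(\fb_{L_i}),\qquad Z_i\subset A_i\ \text{ of codimension }c.
\]
Let $\tau$ be its limit; then $\tau\ge1$ by \cite{p}. Choose $\mu>\tau$ such that $\Sigma_{c-1}$ does not meet the interval $(\tau,\mu]$. After dropping finitely many terms, we can choose $k$ with $\tau_i+c/k\le\mu$ for all $i$.

\smallskip\noindent\emph{Step 1: an auxiliary ideal.} The set
\[
Y=\{f\in(\C[x]/\fm^k)^c\mid \lct((f)+\fm^k)\le\mu\}
\]
is closed, and it is stable under multiplication by the group $G=(\C[x]/\fm^k)^\times$. In particular it is a cone. Fix $n\ge1$ such that $Y$ is the zero set of the space $I$ of forms of degree $n$ vanishing on it.

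Let $f$ be a tuple of at least $c$ elements of $K[[x]]$, where $K\supset\C$. We denote by $\fq(f)\subset K[[x]]$ the ideal obtained by evaluating the forms of $I$ on the Taylor coefficients $\partial^\alpha f_j/\alpha!$, $|\alpha|<k$, of all $c$-element subtuples of $f$.

Fix $i$, and drop it from the notation until the end of Step 2, except in $\tau_i$. Choose a subspace $U\subset\Lie A$ complementary to the tangent space of $Z$ at a smooth point $z_0$, with linear coordinates $x_1,\dots,x_c$. Apply the same construction to all $c$-tuples of sections of $L$, using local trivializations of $L$ and the invariant vector fields $\partial/\partial x_j$. Since $I$ is $G$-stable, this defines an ideal sheaf $\fq$ on $A$. It is $K(L)$-invariant.

The representation $I$ has a $G$-stable complete flag, and $u\in G$ acts on each successive quotient by $u(0)^{-n}$. The jets along $U$ of the transition functions of $L$ form a $G$-valued cocycle. The associated bundle with fibre $I$ is thus $\mathcal U\otimes L^{-n}$, where $\mathcal U$ is an iterated extension of trivial line bundles. Each $c$-tuple of sections gives a map $\mathcal U\otimes L^{-n}\to\OO_A$, and the images of these maps generate $\fq$. Hence $\fq\otimes L^n$ is a quotient of a nef vector bundle.

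For $y\in A$ let $\fa_y\subset\C[[x]]$ be the restriction of $\fb_L$ to the germ $y+U$. The ideal generated by $c$ general sections has the same integral closure as $\fa_y$. So the zero locus of $\fq$ is
\[
\{y\in A\mid\lct(\fa_y+\fm^k)\le\mu\}.
\]

\smallskip\noindent\emph{Step 2: a uniform bound.} Near $z_0$, the projection along $U$ restricts to a local isomorphism on $Z$. By Sard's theorem, for almost all $z\in Z$ near $z_0$ a fixed log resolution of $\fb_L$ restricts to a log resolution on the slice $z+U$. Then $\lct(\fa_y)=\lct_y(\fb_L)$ for all $y$ on the slice near $z$. We may also assume that every centre of a divisor of the resolution which passes through $z$ contains $Z$.

For such $z$ we have $\lct(\fa_z)=\tau_i$, so $\fq$ vanishes at $z$ by \eqref{eq:trunc}. Let $y\ne z$ be a nearby point of the slice. The centres through $y$ contain $Z$ strictly. Hence $\lct_y(\fb_L)$ is at least $\tau_i$ and belongs to $\Sigma_{c-1}\cup\{\infty\}$. It is therefore larger than $\mu$, and $\fq$ does not vanish at $y$.

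It follows that $Z$ is an irreducible component of the zero locus of $\fq$. By Theorem \ref{th:inv}, the colength of $\fq$ at $Z$ is at most
\[
N=c!\,n^c,
\]
a number independent of $i$. So for general $z$ the restriction of $\fq$ to $z+U$ contains $\fm^N$.

Modulo $\fm^{N+1}$, this restriction is generated by at most $b=\dim\C[x]/\fm^{N+1}$ of its given generators. Collect the sections involved, add $c$ general sections, and apply Nakayama's lemma. With $r=c(b+1)$, we obtain for each $i$ a tuple $f_i\in\C[[x]]^r$ such that
\begin{equation}\label{eq:fi}
\lct(f_i)=\tau_i,\qquad \fm^N\subset\fq(f_i).
\end{equation}

\smallskip\noindent\emph{Step 3: passage to the limit.} As in \cite{dfm}, let $K$ be a non-principal ultrapower of $\C$, and let $f\in K[[x]]^r$ be the tuple whose coefficients are the sequences of coefficients of the $f_i$. A constructible condition on a finite jet holds for $f$ if and only if it holds for almost all $f_i$.

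By Nakayama's lemma, the inclusion in \eqref{eq:fi} is such a condition. Hence
\begin{equation}\label{eq:f}
\fm^N\subset\fq(f).
\end{equation}
In the same way, for each $l$ we have $\lct((f)+\fm^l)=\lct((f_i)+\fm^l)$ for almost all $i$. By \eqref{eq:trunc},
\[
\tau<\lct((f)+\fm^l)\le\tau+c/l\qquad\text{for all }l.
\]
Thus $\lct(f)=\tau$. A divisor computing this threshold cannot be centred at $\fm$, for then $\lct((f)+\fm^l)=\tau$ for large $l$. So there is a prime $\fp\ne\fm$ at which $(f)$ has threshold $\tau$.

Let $\kappa$ be the residue field of $\fp$, and consider the Taylor homomorphism
\[
\rho\colon K[[x]]_\fp\longrightarrow\kappa[[y_1,\dots,y_c]],\qquad
h\longmapsto\sum_\alpha\frac{\partial^\alpha h \bmod \fp}{\alpha!}\,y^\alpha .
\]
It is local and induces the identity on residue fields. By the Jacobian criterion \cite[Theorem 30.10]{m}, it sends a regular system of parameters to part of one. Its target is therefore a power series ring over the completion of its source, and so $\lct(\rho(f))=\tau$.

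Since $\tau+c/k\le\mu$, inequality \eqref{eq:trunc} shows that the truncation of every $c$-element subtuple of $\rho(f)$ lies in $Y(\kappa)$. This means that $\fq(f)\subset\fp$, which contradicts \eqref{eq:f}. \qed

\subsection{Proof of the Corollary}
(a) Let $R$ be the local ring of $A$ at the given point. The distinguished subvarieties of $\fb_L$ through this point have codimension at most $c$. By \S\ref{s:A}, and by Theorem \ref{th:inv} in codimension one, the corresponding coefficients $r_i$ are at most $c!/2$. Hence $(\sqrt{\fb_L})^{\,c\cdot c!/2}R$ lies in the integral closure of $\fb_L^cR$. As $R$ is regular of dimension $c$, this closure lies in $\fb_LR$ by the Brian\c con--Skoda theorem \cite{ls}.

\smallskip\noindent (b) Finitely many of the translates define the intersection. Its ideal, twisted by $\Theta$, is then a quotient of a direct sum of numerically trivial line bundles, and Theorem \ref{th:inv} gives the bound $c!$. The bound is attained by the divisors $\Theta_0,\dots,\Theta_{n-1}$ of \S\ref{s:A}, which meet in codimension $n$ with multiplicity $n!$. If $S$ is a finite subgroup, the intersection becomes a base scheme after an isogeny \cite[\S2.3]{p}, and Theorem A applies.

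\smallskip\noindent (c) Let $\mathfrak j$ be the ideal generated by a local equation of $\Theta$ and its first derivatives. Then $\mathfrak j(\Theta)$ is a quotient of the bundle of differential operators of order $\le1$ on $\OO_A(\Theta)$. This bundle is an extension of $T_A$ by $\OO_A$, so it is nef, and $e_Z(\mathfrak j)\le c!$ by Theorem \ref{th:inv}. If $m=\operatorname{mult}_Z\Theta$, then $\mathfrak j$ lies in the $(m-1)$-st power of the maximal ideal of $\OO_{A,Z}$. Hence $(m-1)^c\le e_Z(\mathfrak j)\le c!$. \qed

\end{document}
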